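\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\E}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Trim}{\operatorname{Trim}}
\newcommand{\eps}{\varepsilon}

\title{Rapid mixing for weighted\\ random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1996 Denise, Vasconcellos and Welsh proposed a Markov chain for generating a random planar graph on $n$ labelled vertices: choose a pair of vertices, delete the edge between them if there is one, and otherwise insert it if planarity allows. We prove that this chain mixes in time polynomial in $n$, from every initial graph.

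The result holds throughout McDiarmid's weighted model. That is, for every edge weight and every component weight, the Glauber dynamics of the random cluster model conditioned on planarity has an inverse polynomial spectral gap. The proof takes a planar graph apart by local changes, in such a way that no intermediate graph occurs much more often than its Boltzmann weight predicts.
\end{abstract}

\section{Introduction}\label{sec.intro}

Let $\cp_n$ be the set of planar graphs with vertex set $[n]=\{1,\dots,n\}$. The study of a random member of $\cp_n$ began with Denise, Vasconcellos and Welsh~\cite{dvw}. They introduced a Markov chain which converges to the uniform distribution by inserting and deleting single edges, and they left open how fast it converges.

Much has since been learnt about the limiting distribution. McDiarmid, Steger and Welsh~\cite{msw} established its basic properties by combinatorial arguments. Gim\'enez and Noy~\cite{gn}, building on~\cite{bgw}, found the asymptotic number of planar graphs. McDiarmid~\cite{mcd} gave weights to edges and components, and obtained results on smoothness, connectivity and the 2-core in that setting. There are also polynomial time samplers which work from generating functions~\cite{bgk,fusy}.

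None of this work bounds the mixing time of the original chain (see for example~\cite[Section 1.2]{fps}), and to our knowledge no polynomial bound has been proved for any choice of weights. The general theory for matroids~\cite{alov} does not apply, since planar graphs are not the independent sets of a matroid. Here we prove a polynomial bound for all weights.

\subsection{The model}

Graphs are finite and simple. We write $v(G)$, $e(G)$ and $\kappa(G)$ for the numbers of vertices, edges and components of $G$. Following~\cite{mcd}, fix a \emph{weighting} $\tau=(\lambda,\nu)$ with $\lambda,\nu>0$, put $\tau(G)=\lambda^{e(G)}\nu^{\kappa(G)}$, and let $\tau(\cb)=\sum_{G\in\cb}\tau(G)$. Our distribution is
\[
 \pi_n(G)=\tau(G)/\tau(\cp_n)\qquad (G\in\cp_n).
\]
This is the random cluster measure on the complete graph, conditioned on planarity.

One step of the \emph{Glauber chain} from $G\in\cp_n$ is as follows. Choose a pair $e$ of vertices uniformly at random, and let $G'=G\triangle e$ be the result of changing the status of $e$. If $G'$ is planar, move to it with probability $\tau(G')/(\tau(G)+\tau(G'))$. In every other case stay at $G$. The chain is irreducible, and reversible with respect to $\pi_n$. The chain of~\cite{dvw} always moves to $G'$ when $G'$ is planar, so for $\tau=(1,1)$ the Glauber chain is its lazy version.

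The \emph{mixing time} $t_{\rm mix}(\eps)$ is the least number of steps after which the chain is within $\eps$ of $\pi_n$ in total variation, whatever the initial graph.

\subsection{Overview of main results}

Our main result is that for each $\tau$ there is a constant $C$ with
\begin{equation}\label{eq.main}
 t_{\rm mix}(\eps)\le n^{C}\log(1/\eps)\qquad (n\ge2,\ 0<\eps\le\tfrac12).
\end{equation}
In particular the dynamics has no slow phase as $\lambda$ and $\nu$ vary. This is not a general feature of minor-closed classes: in Section~\ref{sec.conc} we give a bridge-addable minor-closed class on which the chain is exponentially slow for every $\tau$.

We use the method of multicommodity flows~\cite{sinclair}. To travel from a graph $X$ to a graph $Y$, we take $X$ apart and spend the released vertices on building $Y$. This plan is due to Caraceni and Stauffer~\cite{cs}, who used it to prove polynomial mixing for edge flips on quadrangulations. The difficulty is to take $X$ apart without passing through atypical graphs. Up to $n$ vertices must be removed, so a constant loss for each would be fatal.

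Two ingredients overcome this. The first handles 3-connected graphs. These are encoded by binary trees through the bijection of Fusy, Poulalhon and Schaeffer~\cite{fps}, and deleting a leaf of the tree deletes or contracts one edge of the graph. Luczak and Winkler~\cite{lw} showed how to grow a uniform binary tree leaf by leaf, and Addario-Berry~\cite{ab} combined their scheme with this bijection to grow 3-connected maps. Our trees are not uniform, even when $\tau=(1,1)$, since their two colours of nodes carry separate weights. We give a different scheme, organised by height instead of size, which works for all weights.

The second ingredient handles the nesting of 3-connected components, which can be deep. In a graph with at most $s$ vertices we remove only pieces with more than $s^{3/4}$ vertices. Such pieces are so rare under the Boltzmann weights that removing any number of them distorts the distribution by a bounded factor. This gives a recursion from $s$ to $s^{4/5}$, which can afford a loss polynomial in $s$ at each level.

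\section{Statement of main results}\label{sec.results}

We first state the mixing theorem, and then the two results on which it rests.

\subsection{Rapid mixing}

\begin{theorem}\label{thm.mix}
For each weighting $\tau$ there is a constant $C$ such that, for all $n\ge2$, the Glauber chain on $\cp_n$ has spectral gap at least $n^{-C}$ and satisfies~\eqref{eq.main}. For $\tau=(1,1)$ and $n\ge5$, the bound~\eqref{eq.main} also holds for the original chain of Denise, Vasconcellos and Welsh.
\end{theorem}

Applying the spectral gap bound to an indicator function gives an isoperimetric inequality for the set of planar graphs.

\begin{corollary}
Let $\cb\subseteq\cp_n$ with $\pi_n(\cb)\le\frac12$. Then the graphs in $\cb$ which differ in one edge from a graph in $\cp_n\setminus\cb$ have total probability at least $\frac12n^{-C}\pi_n(\cb)$.
\end{corollary}

\subsection{Dismantling a planar graph}

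Let $\cc_n$ be the set of connected graphs in $\cp_n$. We use one result of analytic enumeration, due to Gim\'enez and Noy~\cite{gn}: for each $\lambda>0$ there are $\rho>0$ and $c>0$ such that
\begin{equation}\label{eq.gn}
 \sum_{G\in\cc_n}\lambda^{e(G)}\sim c\,n^{-7/2}\rho^{-n}\,n!.
\end{equation}
(For general $\lambda$ this follows from the singular expansion which gives their estimate for graphs with a prescribed edge density.) As in~\cite{mcd}, the \emph{Boltzmann weight} of an unlabelled planar graph $G$ is
\[
 \mu(G)=\rho^{v(G)}\lambda^{e(G)}/\aut(G),
\]
where $\aut(G)$ is the number of automorphisms. Thus $\mu(G)$ is the sum of $\rho^{v(G)}\lambda^{e(G)}/v(G)!$ over the copies of $G$ on $[v(G)]$. Sums involving $\mu$ are over unlabelled graphs. By~\eqref{eq.gn}, the connected graphs of order $n$ have total weight $\Theta(n^{-7/2})$.

A \emph{reduction} of a planar graph is one of three operations: deleting an edge; inserting an edge so that the graph remains planar; or contracting an edge $uv$ which lies in at most four triangles. We keep the vertex set fixed, so a contraction merges $u$ into $v$ and leaves $u$ behind as an isolated vertex.

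Two unlabelled planar graphs are \emph{close} if their orders differ by at most $2$ and, after isolated vertices are added, each can be obtained from one and the same planar graph by at most four reductions. Closeness is preserved by taking the disjoint union, written $\sqcup$, with a fixed planar graph. A \emph{walk} is a finite sequence of unlabelled planar graphs in which consecutive terms are close.

A \emph{dismantling rule} for a set $\mathcal X$ of connected planar graphs gives, for each $X\in\mathcal X$, a random walk from $X$ to the graph with no vertices. Its \emph{load} on a graph $H$ is
\[
 \sum_{X\in\mathcal X}\mu(X)\ \E[\mbox{number of visits to $H$ by the walk from $X$}].
\]

\begin{theorem}\label{thm.dis}
For each $\lambda>0$ there is a constant $C$ with the following property. For every $s\ge3$ there is a dismantling rule $D_s$ for the connected planar graphs of order at most $s$ such that, with $L=C(1+\log\log s)$:
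\begin{description}
\item[(a)] every walk has at most $s^C$ steps;
\item[(b)] in the walk from $X$, every graph has at most $v(X)$ vertices and at most $L$ components, and its order exceeds that of any earlier graph by at most $L$;
\item[(c)] the load on each graph $H$ is at most $s^C\mu(H)$.
\end{description}
\end{theorem}

\subsection{Trimming binary trees}

We use colours $0$ (black) and $1$ (white), and write $\bar c=1-c$. A \emph{$c$-tree} is either empty, or consists of a root node of colour $c$ with an ordered pair of $\bar c$-trees. A \emph{tree} will mean a $0$-tree or a $1$-tree. A \emph{leaf} is a node whose two subtrees are empty. Given $z_0,z_1>0$, let $w(t)$ be the product over the nodes of $t$ of the numbers $z_c$ given by their colours.

\begin{theorem}\label{thm.trim}
Suppose that $\sum_t w(t)<\infty$. Then there is a constant $C$ such that, for every $m\ge2$, there is a randomised rule which empties any tree with at most $m$ nodes by deleting leaves one at a time, and which satisfies
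\[
 \sum_t w(t)\,\pr(\mbox{the rule started at $t$ visits $t'$})\le m^C\,w(t')
\]
for every tree $t'$. The sum is over trees with at most $m$ nodes.
\end{theorem}

\subsection{Plan of the rest of the paper}

Section~\ref{sec.prelim} collects some facts about cutting and gluing planar graphs. Theorem~\ref{thm.trim} is proved in Section~\ref{sec.trim}, and Section~\ref{sec.three} relates trees to 3-connected graphs. We prove Theorem~\ref{thm.dis} in Section~\ref{sec.dis} and Theorem~\ref{thm.mix} in Section~\ref{sec.mix}, and close with some remarks.

\section{Preliminary general results}\label{sec.prelim}

When the graphs under discussion have order $O(s)$, where $s\ge2$, we write $A\lesssim B$ to mean that $A\le s^aB$ for a constant $a$ depending only on $\tau$. We often use the following crude estimate, which follows by counting labelled copies. Suppose that an operation changes the numbers of vertices and edges by bounded amounts, and can be undone once a bounded number of vertices and bits are specified. Then the graphs which it sends to $H$ have total weight $\lesssim\mu(H)$.

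\subsection{Substitutions}

A \emph{bud} is a connected planar graph with one distinguished vertex, its \emph{pole}. A \emph{two-pole graph} is a connected graph $P$ with an ordered pair of distinct poles $p,q$ such that $P+pq$ is planar; here $P+pq=P$ if the edge is already present. Vertices other than poles are \emph{inner}. A two-pole graph is a \emph{link} if every component of $P-\{p,q\}$ has neighbours at both poles. A bud or link with no inner vertices is \emph{trivial}. If $P$ has $i$ inner vertices, let $\mu^\circ(P)=\rho^i\lambda^{e(P)}/\aut(P)$, where automorphisms must fix the poles.

Let $F$ be a labelled planar graph with its edges oriented arbitrarily. A \emph{substitution} $d$ assigns a bud to each vertex of $F$ and a two-pole graph to each edge. We obtain a planar graph $F[d]$ by attaching each bud at its pole and replacing each edge by its two-pole graph. Put
\[
 W(F,d)=\rho^{v(F)}\prod_P\mu^\circ(P),
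\]
the product being over all the assigned graphs. We call $d$ a \emph{decoration} if all its two-pole graphs are links. A \emph{presentation} of a labelled graph $X$ as $F[d]$ is a choice of the vertices of $X$ which play the roles of the vertices of $F$, and of the subgraphs which play the roles of the assigned graphs.

\begin{lemma}\label{lem.glue}
{\rm (a)} $W(F,d)=N\mu(F[d])$, where $N\ge1$ is the number of presentations as $F[d]$ of a fixed copy of this graph.

{\rm (b)} Let the buds range over a family of total $\mu^\circ$-weight $\alpha$, and the two-pole graphs over a family of total weight $\beta$ which is closed under exchanging the poles. Then the graphs $F[d]$ so obtained have total $\mu$-weight at most $(\rho\alpha)^{v(F)}\beta^{e(F)}/\aut(F)$.

{\rm (c)} The buds and two-pole graphs with more than $\theta$ inner vertices have total weight $O(\theta^{-3/2})$.
\end{lemma}

\begin{proof}
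Let $F[d]$ have $m$ vertices and $e$ edges. By the product rule for exponential generating functions, both sides in (a) equal $\rho^m\lambda^e/m!$ times the number of graphs on $[m]$ equipped with a presentation as $F[d]$. Part (b) follows by summing over $d$, since the automorphisms of $F$ act freely on presentations. For (c), a bud is a connected planar graph with a marked vertex. A two-pole graph $P$ is determined by $P+pq$, a marked oriented edge, and one bit. So by~\eqref{eq.gn} those of order $k$ have weight $O(k\cdot k^{-7/2})$.
\end{proof}

In particular
\begin{equation}\label{eq.xy}
 x=\rho\sum_{\text{buds }P}\mu^\circ(P)\quad\mbox{and}\quad y=\sum_{\text{links }P}\mu^\circ(P)
\end{equation}
are finite. The sum of $W(F,d)$ over all decorations $d$ of $F$ is $x^{v(F)}y^{e(F)}$.

\begin{lemma}\label{lem.unique}
A labelled graph $X$ can be written in at most one way as a decoration of a 3-connected graph $T$ which contains three given vertices of $X$.
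\end{lemma}

\begin{proof}
A further vertex belongs to $T$ if and only if it is joined in $X$ to the three given vertices by three paths which are disjoint apart from their start. This determines $V(T)$. A component of $X-V(T)$ with one neighbour in $T$ belongs to the bud at that vertex. A component with two neighbours belongs to the link between them. So the edges of $T$ and the decoration are determined too.
\end{proof}

\subsection{Cutting off pieces}

A \emph{piece} of a connected planar graph $X$ is an induced subgraph $P$, given the structure of a bud or two-pole graph, which has at least one inner vertex and whose inner vertices have no neighbours outside $P$. To \emph{cut off} $P$, let $H$ be $X$ with the inner vertices of $P$ deleted, and let $Q$ be a separate copy of $P$. If $P$ has two poles, we add the edge between them to both $H$ and $Q$ where it is missing. Then $H$ and $Q$ are connected and planar; for $H$, note that it is a minor of $X$.

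\begin{lemma}\label{lem.cut}
The graphs $X$ and $H\sqcup Q$ are close. The graphs $X$ which yield a given pair $(H,Q)$ have total weight $\lesssim\mu(H)\mu(Q)$, and those which yield a given $H$ have total weight $\lesssim\mu(H)$.
\end{lemma}

\begin{proof}
Let $K$ be the disjoint union of $H$ (without the edge between the poles, if there are two) and $P$, with each pole joined to its copy. Both $H$ and $Q$ can be drawn with their poles on the outer face, so $K$ is planar. Contracting the joining edges, which lie in no triangles, gives $X$. Deleting them and inserting at most two edges gives $H\sqcup Q$.

We recover $X$ from $H$ and $Q$ by specifying the poles in each, and one bit. This gives the first bound. The second follows since the connected planar graphs have finite total weight.
\end{proof}

Call a graph \emph{$\theta$-rigid} if it is $T[d]$ for some 3-connected planar graph $T$ and some decoration $d$ in which every bud and link has at most $\theta$ inner vertices.

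\begin{lemma}\label{lem.piece}
Let $\theta$ be a positive integer, and let $X$ be a connected planar graph with more than $\theta+1$ vertices. Then $X$ has a piece with more than $\theta$ inner vertices such that the graph $Q$ cut off either has at most $3\theta+4$ vertices or is $\theta$-rigid.
\end{lemma}

\begin{proof}
The \emph{size} of a piece is its number of inner vertices. The graph $X$ itself, with any one pole, is a piece of size more than $\theta$. Among the pieces of size more than $\theta$, let $P$ be a smallest one, and suppose that its size exceeds $3\theta+2$. Every smaller piece has size at most $\theta$. Also a one-pole piece no larger than $P$ has size at most $\theta+1$, since we may make a neighbour of its pole into a second pole. Hence $P$ has two poles $p,q$.

Sort the components of $P-\{p,q\}$ into those attached only to $p$, only to $q$, and to both. Each non-empty group gives a piece. If one of the first two groups is non-empty, then $P$ has size at most $2(\theta+1)+\theta$. If the third group has several components, we split it in two and get the bound $2\theta$. So $P-\{p,q\}$ is connected and attached to both poles.

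No vertex $u$ separates $p$ from $q$ in $Q-pq$. Otherwise the inner vertices other than $u$ would be shared among at most three smaller pieces, with pole sets $\{p,u\}$, $\{u\}$ and $\{u,q\}$, and $P$ would have size at most $3\theta+1$.

Thus the block of $Q$ containing $pq$, with that edge deleted, is neither a series nor a parallel network. By the decomposition theorem of Trakhtenbrot and Tutte (see~\cite{walsh}), this block arises from a 3-connected graph $T$ containing $pq$ by substituting networks for the other edges. So $Q$ is a decoration of $T$. Each non-trivial bud or link in it is a piece of $X$ smaller than $P$, and hence $Q$ is $\theta$-rigid.
\end{proof}

\subsection{Joining components}

The next lemma restates the argument used in~\cite{msw} and~\cite{mcd} to bound the probability of being connected.

\begin{lemma}\label{lem.join}
Start from a graph with law $\pi_n$. While it is disconnected, insert an edge chosen uniformly among the pairs in different components. Then each $G\in\cp_n$ is visited with probability at most $e^{\nu/\lambda}\pi_n(G)$. In particular $\tau(\cp_n)\le e^{\nu/\lambda}\tau(\cc_n)$.
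\end{lemma}

\begin{proof}
Let $m_k$ be the maximum of $\pr(G\mbox{ is visited})/\pi_n(G)$ over graphs with $k$ components. Such a graph has at most $n-k$ bridges, and deleting one multiplies its weight by $\nu/\lambda$. In a graph with $k+1$ components there are at least $k(n-k)$ pairs to choose from. Hence $m_n=1$ and $m_k\le1+\nu m_{k+1}/(\lambda k)$, which gives $m_k\le e^{\nu/\lambda}$. The last claim follows by summing over connected $G$.
\end{proof}

\section{Trimming trees: proof of Theorem~\ref{thm.trim}}\label{sec.trim}

The \emph{height} of a tree is the largest number of nodes on a path from its root. Let $Z^c_h$ be the total weight of the $c$-trees of height at most $h$, and let $p^c_h$ be the probability measure $w/Z^c_h$ on these trees. Then
\[
 Z^c_0=1,\qquad Z^c_h=1+z_c\,(Z^{\bar c}_{h-1})^2,
\]
and $Z^c_h$ increases strictly to a finite limit $Z^c_\infty$.

We have $Z^c_{h+2}=\phi(Z^c_h)$, where $\phi(u)=1+z_c(1+z_{\bar c}u^2)^2$. The differences $r_h=Z^c_\infty-Z^c_h$ are positive and tend to $0$, so $\phi'(Z^c_\infty)\le1$. Since $\phi''$ is bounded away from zero on $[1,\infty)$, we get $r_{h+2}\le r_h-br_h^2$ for some $b>0$. Hence $r_h=O(1/h)$. Writing $\delta_h=\sum_c(Z^c_h-Z^c_{h-1})$, we deduce that
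\begin{equation}\label{eq.log}
 \sum_{h=1}^m h\,\delta_h\le\sum_c\sum_{h=0}^{m-1}(Z^c_\infty-Z^c_h)=O(\log m).
\end{equation}

For $h\ge1$ we define a procedure $\Trim_h$, which turns a $c$-tree of height at most $h$ into one of height at most $h-1$ by deleting leaves. If the tree is empty, it does nothing. Otherwise it performs two stages.
\begin{description}
\item[(i)] If $h\ge2$, apply $\Trim_{h-1}$ to the left subtree, and then to the right subtree.
\item[(ii)] With probability $(1/Z^c_{h-1}-1/Z^c_h)/(1-1/Z^c_h)$, empty the tree as follows. For $k=h-2,h-3,\dots,1$ in turn, apply $\Trim_k$ to the left subtree and then to the right subtree. Finally delete the root, which is now a leaf.
\end{description}
All random choices are independent. For $h=1$ the probability in (ii) equals $1$.

We claim that $\Trim_h$ transforms $p^c_h$ into $p^c_{h-1}$. This is clear for $h=1$. For $h\ge2$, given that the input is non-empty, its subtrees are independent with law $p^{\bar c}_{h-1}$. By induction, after stage (i) they are independent with law $p^{\bar c}_{h-2}$. After stage (ii) the tree is empty with probability $1/Z^c_{h-1}$. This proves the claim.

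For a leaf $u$ of a $c$-tree $t$, let $q^c_h(t,u)$ be the probability that $\Trim_h$, with input of law $p^c_h$, at some moment deletes $u$ from $t$. Let $g_h$ be the least number $g\ge1$ such that
\[
 q^c_k(t,u)\le g\,w(t)/Z^c_k\qquad\mbox{for all $k\le h$ and all $c,t,u$}.
\]
If $u$ is the root then $t$ has one node, and $q^c_h(t,u)Z^c_h/w(t)\le Z^c_\infty/z_c$.

Otherwise let $t_1,t_2$ be the subtrees of the root, so that $w(t)=z_cw(t_1)w(t_2)$. During stage (i), the subtree containing $u$ undergoes $\Trim_{h-1}$ from the law $p^{\bar c}_{h-1}$. Meanwhile the other subtree is independent of it, with law $p^{\bar c}_{h-1}$ or $p^{\bar c}_{h-2}$. So this stage contributes to $q^c_h(t,u)$ at most
\[
 \Big(1-\frac1{Z^c_h}\Big)\,g_{h-1}\,\frac{w(t_1)w(t_2)}{Z^{\bar c}_{h-1}Z^{\bar c}_{h-2}}
 =g_{h-1}\,\frac{w(t)}{Z^c_h}\cdot\frac{Z^{\bar c}_{h-1}}{Z^{\bar c}_{h-2}}
 \le g_{h-1}\,\frac{w(t)}{Z^c_h}\,(1+\delta_{h-1}).
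\]
Stage (ii) is carried out with overall probability $1/Z^c_{h-1}-1/Z^c_h$, and makes fewer than $h$ calls on the subtree containing $u$. Since every $Z$ is at least $1$, it contributes at most
\[
 \Big(\frac1{Z^c_{h-1}}-\frac1{Z^c_h}\Big)\,h\,g_{h-1}\,w(t_1)w(t_2)
 \le g_{h-1}\,\frac{w(t)}{Z^c_h}\cdot\frac{h\delta_h}{z_c}.
\]
Therefore, for a constant $A$, we have $g_1\le A$ and
\[
 g_h\le\max\big\{A,\ g_{h-1}(1+\delta_{h-1}+Ah\delta_h)\big\}\qquad(h\ge2).
\]
By~\eqref{eq.log}, $g_m\le m^{O(1)}$.

Our rule applies $\Trim_m,\Trim_{m-1},\dots,\Trim_1$ in turn. On $c$-trees with at most $m$ nodes, $w\le Z^c_\infty\,p^c_m$. If the input has law $p^c_m$ then the input to each $\Trim_h$ has law $p^c_h$. A non-empty tree $t'$ which is visited has at most $m$ leaves, one of which is deleted next. So the sum in the theorem is at most $Z^c_\infty\,m^2g_m\,w(t')$. For empty $t'$ it is at most $Z^c_\infty$. This completes the proof. \hfill$\Box$

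\section{Trees and 3-connected graphs}\label{sec.three}

We quote two bijections. Call a plane map \emph{irreducible} if it has no multiple edges and each 4-cycle bounds a face. A \emph{dissection} is an irreducible map whose outer face is bounded by a 6-cycle and whose other faces are quadrangles.

The first bijection is the classical angular mapping~\cite[Theorem 3.1]{fps}. Take an irreducible quadrangulation of the sphere with at least six faces, properly coloured black and white, and draw the black diagonal of every face. This gives a bijection onto the 3-connected planar maps.

The second is the \emph{closure}~\cite[Theorem 1.1 and Section 4.1]{fps}. It is a bijection from the unrooted plane trees with $k\ge1$ nodes, each of degree three when dangling half-edges or \emph{stems} are counted, to the dissections with $k$ inner vertices. To perform it, walk counterclockwise around the tree. Whenever a stem is followed immediately by three edges, attach it to the far end of the third, creating a quadrangle and a new edge. When this is no longer possible, attach the remaining stems to an enclosing hexagon so that all inner faces are quadrangles; this can be done in only one way up to rotation.

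We apply the closure to a non-empty tree $t$ by regarding its empty subtrees as stems and adding one more stem at the root. If $t$ has $k$ nodes then there are $k+2$ stems and $2k-2$ sides of edges. Index the corners met in walking repeatedly around $t$ by the integers. Give them labels $\ell(i)$ which increase by $2$ across a stem and decrease by $1$ along an edge, so that each circuit adds $6$. We label one corner just after the root stem with the colour of the root. Then the parity of each label is the colour of its node.

Name the hexagon vertices $h_0,\dots,h_5$, with indices modulo $6$. Let $N_i(a)$ be the node at the first corner after $i$ with label $a$, and let $N_i(a)=h_a$ if there is no such corner.

\begin{lemma}\label{lem.faces}
For a suitable naming of the hexagon, the inner faces of the closure correspond to the stems as follows. If a stem at a node $u$ lies between corners $i$ and $i+1$, and $\ell(i)=a$, then its face has vertices $u$, $N_i(a+1)$, $N_i(a)$, $N_i(a-1)$ in order.
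\end{lemma}

\begin{proof}
For $b\in\{a-1,a,a+1\}$, the first corner after $i$ with label $b$ is also the first with label at most $b$. Closing a stem replaces the labels $a,a+2,a+1,a,a-1$ by $a,a-1$. This creates the stated face. It does not affect the vertices $N_j(b)$ associated with other stems, since the three corners removed follow a corner whose label is no larger.

When no further stem can be closed, consecutive stems are separated by $0$, $1$ or $2$ edges. So their labels $a$ increase by $2$, $1$ or $0$ respectively, and by $6$ in a circuit. Attaching each of them to $h_{a-1}$ gives the stated quadrangle in each of the three cases.
\end{proof}

Let $\Gamma(t)$ be the graph on the black nodes of $t$ and $h_0,h_2,h_4$ whose edges are the black diagonals of the inner faces. The stem in Lemma~\ref{lem.faces} gives the edge $uN_i(a)$ if $a$ is even, and the edge $N_i(a+1)N_i(a-1)$ if $a$ is odd. If $t$ has one node then $\Gamma(t)$ is $K_{1,3}$ or $K_3$.

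\begin{lemma}\label{lem.gamma}
{\rm (a)} $\Gamma(t)$ is a connected simple planar graph.

{\rm (b)} Deleting a non-root white leaf of $t$ deletes an edge of $\Gamma(t)$. Deleting a non-root black leaf contracts an edge of $\Gamma(t)$ which lies in no triangle.

{\rm (c)} Every 3-connected planar graph is obtained from some $\Gamma(t)$ by adding two edges.

{\rm (d)} A labelled graph $X$ has at most $v(X)^{O(1)}$ presentations as $\Gamma(t)[d]$, where $t$ ranges over all non-empty trees and $d$ over all decorations.
\end{lemma}

\begin{proof}
Fill the outer face of the closure with a \emph{cap}. This consists of a 6-cycle $g_0\cdots g_5$, the six edges $g_jh_j$, and a vertex joined to $g_0,g_2,g_4$. A 4-cycle which uses an edge $g_jh_j$ uses exactly two such edges, and so bounds a face. The three 4-cycles within the cap also bound faces. Hence we have an irreducible quadrangulation, and its black diagonals form a 3-connected graph $\Gamma^+(t)$. This graph consists of $\Gamma(t)$ and a fixed graph attached at $h_0,h_2,h_4$. In particular $\Gamma(t)$ is simple and planar.

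(b) Let the leaf $u$ have corners $i+1,i+2,i+3$, and let $\ell(i)=a$. The corners $i,\dots,i+4$ have labels $a,a-1,a+1,a+3,a+2$. Deleting $u$ removes the middle three in each circuit, and puts one stem in their place. Write $N(b)$ for $N_{i+3}(b)$, so that $N(a+2)$ is the parent of $u$.

Consider a stem not at $u$. The corners which define its face are reached by downward steps. So the only deleted corner that it can use is $i+1$, or a repetition of it in another circuit. In that case the vertex $u$ of the face is replaced by $N(a-1)$.

If $u$ is white then $a$ is even. The stems at $u$ give the edges $N(a)N(a-2)$ and $N(a+2)N(a)$, and the new stem gives the second of these. No other edge changes, so the first edge has been deleted.

If $u$ is black then $a$ is odd. The stems at $u$ give the edges $uN(a-1)$ and $uN(a+1)$, and the new stem gives $N(a-1)N(a+1)$. All other edges at $u$ move to $N(a-1)$. So the edge $uN(a-1)$ has been contracted. No other edge is lost and the result is simple, so this edge lay in no triangle.

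By induction on the number of nodes, $\Gamma(t)$ is connected, which completes (a).

(c) Delete one edge from the quadrangulation of a 3-connected map. Since the map and its dual are simple, two faces merge into a face bounded by a 6-cycle. The result is a dissection with at least two inner vertices, and so it is the closure of a tree. Exactly two diagonals have been lost.

(d) Choose the vertices of $X$ which are to be $h_0,h_2,h_4$, and attach the fixed graph there. Lemma~\ref{lem.unique} then determines $\Gamma^+(t)$ and the decoration. By Whitney's theorem $\Gamma^+(t)$ has just two embeddings, and it has $O(v(X))$ automorphisms. An embedding determines the dissection, and hence determines $t$ up to the choice of the root stem.
\end{proof}

From now on let $z_0=xy$ and $z_1=y$, with $x,y$ as in~\eqref{eq.xy}. If $t$ has $k$ nodes, of which $k_0$ are black, then $\Gamma(t)$ has $k_0+3$ vertices and $k+2$ edges. So, summing over decorations,
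\begin{equation}\label{eq.w}
 \sum_dW(\Gamma(t),d)=x^3y^2\,w(t).
\end{equation}

\begin{lemma}\label{lem.finite}
With these weights, $\sum_tw(t)<\infty$.
\end{lemma}

\begin{proof}
Replace $\rho$ by a smaller positive number in the definitions of $\mu,x,y$. Then the weight of the connected graphs of order $n$ decays exponentially. By~\eqref{eq.w}, Lemma~\ref{lem.glue}(a) and Lemma~\ref{lem.gamma}(d), the total weight $Z$ of the $c$-trees is now finite. The equation $Z=1+z_c(1+z_{\bar c}Z^2)^2$ gives $Z^3\le1/(z_cz_{\bar c}^2)$. Now let the parameter increase to $\rho$ and use monotone convergence.
\end{proof}

\section{Dismantling: proof of Theorem~\ref{thm.dis}}\label{sec.dis}

Put $\theta=\lfloor s^{3/4}\rfloor$ and $s'=\lfloor s^{4/5}\rfloor$. Fix $s_0$ so that $7\theta+4\le s'$ whenever $s>s_0$. For $s\le s_0$, the rule $D_s$ deletes the edges one at a time, and then the vertices. Only finitely many graphs are involved here.

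Now let $s>s_0$, and suppose that $D_{s'}$ has been defined. Let $\Lambda(s')\ge1$ be such that its load on each $H$ is at most $\Lambda(s')\mu(H)$. The exponents hidden in $\lesssim$ below do not depend on the induction. We speak of the load on a pair of graphs, or on other data, in the obvious sense.

\subsection{Removing a piece}

To \emph{remove} a piece of the current graph, we cut it off to get $H\sqcup Q$, dismantle $Q$ while leaving $H$ alone, and then continue from $H$. By Lemma~\ref{lem.cut} this produces a walk. Call the current graph \emph{principal} if no removal is in progress.

Suppose that the load on each principal graph $X$ is $\lesssim\mu(X)$, and that the graphs $Q$ are dismantled by a rule with load at most $\Lambda\mu$, where $\Lambda\ge1$. By Lemma~\ref{lem.cut}, the load on a pair $(H,Q)$ is $\lesssim\mu(H)\mu(Q)$. So the load on a graph $F$ during removals is
\begin{equation}\label{eq.remove}
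 \lesssim\ \Lambda\sum\mu(H)\mu(H')=\Lambda\,\kappa(F)\,\mu(F)\ \lesssim\ \Lambda\,\mu(F),
\end{equation}
where the sum is over pairs with $H$ connected and $H\sqcup H'\cong F$. Thus it will suffice to bound the load on principal graphs.

\subsection{Rigid graphs}

\begin{lemma}\label{lem.rigid}
There is a dismantling rule for the $\theta$-rigid graphs of order at most $s$ whose load on each graph $H$ is $\lesssim\Lambda(s')\mu(H)$.
\end{lemma}

\begin{proof}
Write the given graph as a decoration of a 3-connected graph $T$, with every bud and link having at most $\theta$ inner vertices. By Lemma~\ref{lem.gamma}(c), $T$ is $\Gamma(t)$ plus two edges, for some tree $t$ with at most $3s$ nodes. Whenever we remove a bud or link below we use $D_{s'}$, and if it is trivial we do nothing.

First remove the links on the two extra edges, and delete these edges. We reach a graph $\Gamma(t)[d]$. By Lemma~\ref{lem.cut} and the crude estimate, the principal graphs so far have load $\lesssim\mu$. By Lemma~\ref{lem.glue}(a), the load on the pair $(t,d)$ is therefore $\lesssim W(\Gamma(t),d)$.

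Next run the rule of Theorem~\ref{thm.trim} on $t$, with $m=3s$, until one node is left. This is possible by Lemma~\ref{lem.finite}. Each leaf deletion deletes or contracts an edge $f$ of the current graph $\Gamma(\cdot)$. We imitate it in the decorated graph. Remove the link on $f$, so that $f$ becomes an ordinary edge. If the leaf is white, delete $f$. If the leaf is black, remove the bud at it and then contract $f$, which lies in no triangle. All other buds and links stay with their vertices and edges.

We bound the load on a pair $(t',d')$ reached in this way. Fix a sequence of leaf deletions from $t$ to $t'$; its probability does not depend on $d$. The decorations $d$ which lead to $d'$ agree with $d'$ on the surviving vertices and edges. Summing over all possible buds and links on the others gives
\[
 \sum_{d}W(\Gamma(t),d)\le\frac{w(t)}{w(t')}\,W(\Gamma(t'),d').
\]
By Theorem~\ref{thm.trim}, the load on $(t',d')$ is $\lesssim W(\Gamma(t'),d')$.

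Now sum over the pairs with $\Gamma(t')[d']\cong H$. By Lemma~\ref{lem.glue}(a) and Lemma~\ref{lem.gamma}(d), the total is $\lesssim\mu(H)$. Every other principal graph in this phase is obtained from one of these by at most two removals, and so it too has load $\lesssim\mu$.

When one node is left, the graph is a decoration of $K_{1,3}$ or $K_3$. It has at most $7\theta+4\le s'$ vertices, and we finish with $D_{s'}$. The lemma now follows from~\eqref{eq.remove}.
\end{proof}

\subsection{General graphs}

Let $X$ be connected with $v(X)\le s$. If $v(X)\le s'$ we apply $D_{s'}$. Otherwise $D_s$ proceeds in three steps.
\begin{enumerate}
\item Four times, contract an edge at a vertex of minimum degree, and discard the isolated vertex produced. The degree is at most $5$, so each contraction is a reduction. Call the result $X_0$.
\item While the current graph has more than $s'$ vertices, remove a piece given by Lemma~\ref{lem.piece}. The graph cut off is dismantled by $D_{s'}$ if its order is at most $s'$, and by Lemma~\ref{lem.rigid} otherwise.
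\item Apply $D_{s'}$ to the graph which remains.
\end{enumerate}
By the crude estimate, the graphs in step 1 have load $\lesssim\mu$.

Let $H$ be a principal graph in step 2. We claim that $X_0=H[d]$ for a substitution $d$ in which each bud and each two-pole graph is either trivial or has more than $\theta$ inner vertices. This holds at the start. Suppose that it holds for $H$, and that we remove a piece $P$. Combine $P$ with the graphs substituted at its inner vertices and on its edges, and, if it has only one pole, with the bud at that pole. The result is a bud or two-pole graph with more than $\theta$ inner vertices, which we substitute at the pole of $P$ or on the edge between its poles. This proves the claim.

By Lemma~\ref{lem.glue}(b) and (c), the graphs $X_0$ which can lead to $H$ have total weight at most
\begin{equation}\label{eq.history}
 \mu(H)\,\big(1+O(\theta^{-3/2})\big)^{v(H)+e(H)}\le\mu(H)\exp\big(O(s^{-1/8})\big).
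\end{equation}
Each $H$ occurs at most once as a principal graph in step 2. So all principal graphs have load $\lesssim\mu$. By~\eqref{eq.remove} and Lemma~\ref{lem.rigid}, we may take $\Lambda(s)=s^a\Lambda(s')$ for a constant $a$. Iterating gives $\Lambda(s)=O(s^{5a})$, which proves part (c).

The rule $D_s$ makes $O(s^2)$ calls to $D_{s'}$, and $O(s^2)$ other steps. So part (a) follows in the same way.

For part (b), note that the recursion has $O(1+\log\log s)$ levels. At each level at most two removals are in progress at once: one from step 2, and one from Lemma~\ref{lem.rigid}. Each adds one component and at most two copies of vertices. Apart from these copies, vertices only disappear. This gives both bounds involving $L$. Finally, step 1 discards four vertices, which pays for the copies made at the top level. So by induction no graph in the walk has more than $v(X)$ vertices. \hfill$\Box$

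\section{Rapid mixing: proof of Theorem~\ref{thm.mix}}\label{sec.mix}

In this section $\lesssim$ hides a power of $n$. For an unlabelled $H$ of order $n$, let $\pi_n(H)$ be the total probability of its copies. Then
\begin{equation}\label{eq.pimu}
 \pi_n(H)=\mu(H)\nu^{\kappa(H)}/M_n,\qquad M_n=\tau(\cp_n)\rho^n/n!=\Theta(n^{-7/2}),
\end{equation}
by~\eqref{eq.gn} and Lemma~\ref{lem.join}.

\subsection{A walk between two independent graphs}

\begin{lemma}\label{lem.route}
For $n\ge3$ there is a random walk $G_0,\dots,G_m$ of graphs of order $n$ such that $G_0$ and $G_m$ are independent with law $\pi_n$, always $m\lesssim1$, and the expected number of visits to each $H$ is $\lesssim\pi_n(H)$.
\end{lemma}

\begin{proof}
Take two independent samples from $\pi_n$, and join up their components as in Lemma~\ref{lem.join}, obtaining $X$ and $Y$. These two walks, the second reversed, are the beginning and the end of our walk. By that lemma and~\eqref{eq.pimu}, the laws of $X$ and $Y$ are $\lesssim\mu$.

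Dismantle $X$ and $Y$ independently by $D_n$, giving walks $X_0,\dots,X_p$ and $Y_0,\dots,Y_q$. Put
\[
 a_i=\max_{i'\ge i}v(X_{i'}),\qquad b_j=\max_{j'\ge j}v(Y_{j'}).
\]
By Theorem~\ref{thm.dis}(b), both sequences decrease from $n$ to $0$ in steps of at most $2$, and $a_i-v(X_i)\le L$ and $b_j-v(Y_j)\le L$.

Start at $(i,j)=(0,q)$. While $j>0$, decrease $j$ by one if $a_i+b_{j-1}\le n$, and otherwise increase $i$ by one. Then $n-4\le a_i+b_j\le n$ throughout, and we finish with $j=0$ and $a_i=0$. The graphs $X_i\sqcup Y_j$, padded with isolated vertices to order $n$, form a walk from $X$ to $Y$.

A graph $H$ on this walk has $\kappa=O(1+\log\log n)$ components. By independence and Theorem~\ref{thm.dis}(c), the expected number of visits to it is $\lesssim\sum\mu(A)\mu(B)$. Here the sum is over pairs such that $H$ is $A\sqcup B$ plus isolated vertices. There are at most $3^\kappa$ such pairs, and $\aut(H)\le\kappa!\,\aut(A)\aut(B)$ for each of them. Since $\kappa!\,e^{O(\kappa)}\lesssim1$, the sum is $\lesssim\mu(H)$, and by~\eqref{eq.pimu} this is $\lesssim\pi_n(H)$.
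\end{proof}

\subsection{From reductions to single edges}

Let $N=n+24$ and $\pi=\pi_N$, and fix $f:\cp_N\to\mathbb R$. Put
\[
 \xi(G)=\sum_{e:\,G\triangle e\in\cp_N}\big(f(G)-f(G\triangle e)\big)^2.
\]
Every possible move of the chain has probability $\Omega(N^{-2})$. So to bound the spectral gap it suffices to prove that
\begin{equation}\label{eq.poincare}
 \Var_\pi f\lesssim\E_\pi\xi.
\end{equation}

For $H\in\cp_N$, let $S(H)$ be the set of graphs in $\cp_N$ from which $H$ can be obtained by at most four reductions. Let $\Delta(H)=\max_{K\in S(H)}(f(K)-f(H))^2$.

\begin{lemma}\label{lem.delta}
$\E_\pi\Delta\lesssim\E_\pi\xi$.
\end{lemma}

\begin{proof}
A reduction which contracts $uv$ can be carried out by at most $3N$ changes of single edges. First delete the edges from $u$ to its common neighbours with $v$. Then fix an embedding, and let $u'$ be the neighbour of $u$ which follows $v$ in the rotation at $u$. Insert the edge $vu'$ across the face containing the path $vuu'$, and delete $uu'$. Repeat until $v$ is the only neighbour of $u$, and finally delete $uv$. Every graph before the last is planar, has at most four triangles on $uv$, and gives the same result when $uv$ is contracted.

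Hence each $K\in S(H)$ is joined to $H$ by a path of at most $12N$ single-edge changes within $S(H)$. By the Cauchy--Schwarz inequality,
\[
 \Delta(H)\le12N\sum_{K\in S(H)}\xi(K).
\]
The set $S(H)$ may be exponentially large. However, each $K$ lies in only $O(N^8)$ of these sets, and $\tau(H)=O(\tau(K))$ whenever $K\in S(H)$. Averaging over $H$ gives the lemma.
\end{proof}

\subsection{Completing the proof}

We first arrange to have some spare vertices. Given $G\in\cp_N$, choose $24$ vertices in turn, each of minimum degree among the vertices not yet chosen, and delete all edges at them. At most $120$ edges are deleted; call the result $G^-$. Each intermediate graph arises from $\lesssim1$ graphs $G$, all of comparable weight. So if $G$ has law $\pi$, then
\[
 \E\big(f(G)-f(G^-)\big)^2\lesssim\E_\pi\xi,
\]
and the law of $G^-$ is $\lesssim\pi$.

Let $\pi'$ be the law of a sample from $\pi_n$ with $24$ isolated vertices added and the labels permuted uniformly. Then $\pi'(G)$ is proportional to $\pi(G)\binom{i(G)}{24}$, where $i(G)$ counts isolated vertices. The previous paragraph shows that $1\lesssim\pi(i(G)\ge24)$. Hence $\pi'\lesssim\pi$, and the law of $G^-$ is $\lesssim\pi'$. It follows that
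\begin{equation}\label{eq.spare}
 \Var_\pi f\le\E\big(f(G)-\E_{\pi'}f\big)^2\lesssim\E_\pi\xi+\Var_{\pi'}f.
\end{equation}
For an unlabelled $H$ of order $n$, let $\bar f(H)$ and $\bar\Delta(H)$ be the averages of $f$ and $\Delta$ over the copies on $[N]$ of $H$ plus $24$ isolated vertices. We split $\Var_{\pi'}f$ into the variance within isomorphism classes and the variance between them.

\emph{Within a class.} Exchanging the label of a vertex $v$ with that of an isolated vertex $u$ gives two graphs which are each one reduction away from a common graph: insert $uv$, and then either delete it or contract it. Any relabelling is a product of at most $3N$ such exchanges. Join a fixed copy to a uniformly random copy by such a sequence, and apply an independent uniform permutation to the whole sequence. The two ends are now independent uniform copies, and every term is a uniform copy. By Cauchy--Schwarz, the variance of $f$ over the copies of $H$ is $\lesssim\bar\Delta(H)$.

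\emph{Between classes.} Let $H$ and $H'$ be close graphs of order $n$. The common graph in the definition has at most $n+8$ non-isolated vertices, and the insertions of edges involve at most $16$ others. So the two sequences of reductions can be performed on $[N]$. Averaging over relabellings gives
\[
 \big(\bar f(H)-\bar f(H')\big)^2\le2\bar\Delta(H)+2\bar\Delta(H').
\]
Summing along the walk of Lemma~\ref{lem.route}, with Cauchy--Schwarz, we get
\[
 \Var_{\pi_n}\bar f=\tfrac12\,\E\big(\bar f(G_0)-\bar f(G_m)\big)^2
 \lesssim\E\sum_{j=0}^m\bar\Delta(G_j)\lesssim\E_{\pi_n}\bar\Delta.
\]

Together these bounds give $\Var_{\pi'}f\lesssim\E_{\pi'}\Delta\lesssim\E_\pi\Delta$. Now~\eqref{eq.poincare} follows from~\eqref{eq.spare} and Lemma~\ref{lem.delta}. This proves the bound on the spectral gap for $N\ge27$, and the finitely many smaller cases are covered by increasing $C$.

The transition operator of the Glauber chain is an average of conditional expectations, so its eigenvalues are non-negative. Also $\log(1/\min_G\pi_n(G))=O(n^2)$. Thus~\eqref{eq.main} follows from the standard bound on mixing time in terms of the spectral gap~\cite[Chapter 12]{lp}.

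For the original chain we must also keep the eigenvalues away from $-1$. We use odd closed walks, as in~\cite{ds}. From any $G$, isolate five vertices by deleting at most $25$ edges, and build $K_5$ minus an edge on them. The chain can stay at the graph reached, by proposing the missing edge. So $G$ lies on a closed walk of the chain of odd length at most $69$, and each transition is used by $\lesssim1$ of these walks. Now $2f(G)$ is an alternating sum of the terms $f(G')+f(G'')$ over the steps of this walk. Hence the transition operator $P$ satisfies $\langle f,f\rangle\lesssim\langle f,(I+P)f\rangle$, as required. \hfill$\Box$

\section{Concluding remarks}\label{sec.conc}

The Glauber chain can be defined on any minor-closed class, and it need not mix rapidly. Let $\ca$ be the class of \emph{apex forests}, that is, graphs which become forests when a suitable vertex is deleted. This class is minor-closed and bridge-addable.

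\begin{prop}
For every $\tau$, the spectral gap of the Glauber chain on the apex forests on $[n]$ is at most $(1+\lambda+o(1))^{-n}$.
\end{prop}

\begin{proof}
Let $\ca^v$ be the set of graphs $G$ on $[n]$ such that $G-v$ is a forest. Joining vertex $1$ to a non-empty set of vertices of a tree shows that $\tau(\ca^1)\ge(e\lambda(1+\lambda)+o(1))^nn!$.

If $G\in\ca^1\cap\ca^v$ with $v\ne1$, then each of $1$ and $v$ has at most one neighbour in each tree of $G-\{1,v\}$. The series $\sum_k(1+\lambda k)^2k^{k-2}\lambda^{k-1}z^k/k!$ converges for $|z|<1/(e\lambda)$. So the exponential formula gives $\tau(\ca^1\cap\ca^v)\le(e\lambda+o(1))^nn!$.

By symmetry among $\ca^1,\ca^2,\ca^3$, the set $\ca^1$ has probability at most $\frac12$ for large $n$. The chain can leave it only from a graph in some $\ca^1\cap\ca^v$. Now use the indicator of $\ca^1$ as a test function.
\end{proof}

It would be interesting to know which addable minor-closed classes mix rapidly. We expect Theorem~\ref{thm.mix} to hold for the graphs embeddable on any fixed surface, but we have not proved this. The main thing missing is a counterpart of Section~\ref{sec.three} for 3-connected maps on the surface.

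Our exponent $C$ depends on $\tau$, and we have made no effort to keep it small. The mixing time is at least of order $n^2$, since a given edge typically survives that long. Finding the true exponent, even for $\tau=(1,1)$, remains open.

\end{document}
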